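\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\bb}{\mathbf b}

\begin{document}
\title{The Pascal automorphism has minimal self-joinings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the Pascal automorphism with the symmetric Bernoulli measure has minimal self-joinings. In particular, it is prime, it commutes only with its powers, and it is weakly mixing. For this measure, this answers the question of M\'ela and Petersen on joinings and factors and confirms Vershik's conjecture on the spectrum.

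As an application, in every strictly ergodic model all pairs are sensitive in the mean, although every factor map onto a non-trivial system is Banach proximal.
\end{abstract}
\maketitle

\section{Introduction}

By a \emph{topological dynamical system} $(Y,S)$ we mean a continuous self-map $S$ of a compact metric space $(Y,d)$. It is \emph{mean equicontinuous} if
\[\limsup_{n\to\infty}\frac1n\sum_{i=0}^{n-1}d(S^iy,S^iy')\]
tends to zero uniformly as $d(y,y')\to0$.

Li, Tu and Ye \cite{LTY} proved that minimal mean equicontinuous systems have discrete spectrum. Qiu and Zhao \cite{QZ} showed that an arbitrary system is mean equicontinuous exactly when the map onto its maximal equicontinuous factor is Banach proximal. They also introduced the relation $Q_{me}$ of sensitivity in the mean, which generates the obstruction to mean equicontinuity. For an invariant measure, discrete spectrum is equivalent to bounded complexity in the averaged metrics \cite{V12,HL}.

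These criteria reduce spectral questions to the statistics of pairs of orbits, that is, to self-joinings. For a concrete system those statistics can be hard to find. A long-standing test case is the \emph{Pascal automorphism} of $\{0,1\}^\N$,
\[T(0^a1^c\,10\,x')=1^c0^a\,01\,x'\qquad(a,c\ge0).\]
It appears in the work of Hajian, Ito and Kakutani \cite{HIK}. Vershik \cite{V81} introduced it as a basic example of an adic transformation, and conjectured that it is weakly mixing. He sketched an approach through averaged metrics in \cite{V11}, and his survey \cite{V16} records that a proof was still missing.

It is known that $T$ is totally ergodic \cite{PS} and loosely Bernoulli \cite{JR}, and that its symbolic models are topologically weakly mixing \cite{MP,FPS}. Adams and Petersen \cite{AP} studied the related distribution of $\theta\binom nk$ modulo one. M\'ela and Petersen \cite[Section 5]{MP} asked for the joinings, or even the factors, of $T$.

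In this paper we determine the self-joinings for the symmetric Bernoulli measure $\mu$. \emph{The only ergodic self-joinings of $(T,\mu)$ are $\mu\times\mu$ and the graphs of the powers of $T$} (Theorem \ref{main}). Hence $T$ is weakly mixing, has no non-trivial factors, and commutes only with its powers (Corollary \ref{cor}). We also describe the relations of \cite{QZ} in its strictly ergodic models (Theorem \ref{models}). Joinings of more than two copies, and the other Bernoulli measures, are not treated.

The proof has three steps. First, if $\theta\binom nk$ is close to an integer on a box of polynomial size, then $\theta$ is extremely close to a rational number that accounts for this (Theorem \ref{rigid}). Second, the spectral measure of a typical tower gives little mass to \emph{every} thin set (Theorem \ref{thin}). Third, two different orbits shear against each other, which confines their correlations to a thin set of frequencies (Lemma \ref{shear}).

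Minimal self-joinings were introduced by Rudolph \cite{Ru}. Deriving extra invariance of a joining from shearing goes back to \cite{JRS} and \cite{Ra}. Lemma \ref{count} is the counting argument of Erd\H{o}s \cite{E40} and Kahane \cite{Ka}, which was applied to spectral measures in \cite{BS}. The smoothing in Lemma \ref{liouville} is in the spirit of \cite{LSV}.

\medskip
Section 2 collects notation and elementary facts. Section 3 deals with binomial coefficients modulo one, Section 4 with spectral measures, and Section 5 with shearing. The main theorem and its consequences are proved in Section 6.

\section{Preliminaries}

Write $e(t)=e^{2\pi it}$. Let $\langle t\rangle$ be the nearest integer to $t$, with ties rounded down, and let $\|t\|=|t-\langle t\rangle|$. For vectors we round coordinatewise and use the maximum norm. The letters $C,c$ denote positive constants, and $H$ denotes an increasing function with $H(\ep)\to0$ as $\ep\to0$. All three may change from line to line. The levels $n,m,N$ below are always assumed large.

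\subsection{Sites}
A \emph{site} is a point $v=(i,j)\in\Z_+^2$. Its \emph{level} is $|v|=i+j$, and
\[b(v)=\binom{i+j}{i},\qquad u(v)=i-j,\qquad \gamma(v)=\frac{\max(|u(v)|,1)}{|v|}.\]
The box $B(v,R)$ is the ball of radius $R$ about $v$ in the maximum norm. A site of level $n$ is \emph{central} if $|u(v)|\le\sqrt n\log n$. In that case $b(v)\ge2^ne^{-C\log^2n}$.

The ratios of neighbouring binomial coefficients give two estimates. If $v,v'$ have level $n$, and their $u$-coordinates satisfy $|u|,|u'|\le n/10$ and $0<|u^2-u'^2|\le n$, then
\begin{equation}\label{mono}
c\le\frac{b(v')-b(v)}{b(v)(u^2-u'^2)/n}\le C.
\end{equation}
If $v$ is central of level $n$, $v'$ has level $n-t$ with $0\le t\le\log_2n$, and $\big||u|-|u'|\big|\le3\log^2n$, then
\begin{equation}\label{model}
b(v')=2^{-t}b(v)\big(1+O(\gamma(v)\log^4n)\big).
\end{equation}

\subsection{The Pascal automorphism}
Let $X=\{0,1\}^\N$ and $\mu=(\frac12,\frac12)^\N$. Outside a countable set, $T$ is a $\mu$-preserving bijection. Its orbits are those of the finite permutations of coordinates, so $T$ is ergodic by the Hewitt--Savage law.

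A \emph{self-joining} is a $T\times T$-invariant probability measure with both marginals $\mu$. We say that $T$ has \emph{minimal self-joinings} if every ergodic self-joining is $\mu\times\mu$ or one of the measures $\Delta_k=(\mathrm{id}\times T^k)_*\mu$, $k\in\Z$.

Let $z_n(x)=(i,j)$ count the ones and the zeros in $x_1\dots x_n$. Order the $b(v)$ words with site $v$ by the last coordinate in which they differ. Let $r_n(x)\in[0,b(v))$ be the rank of $x_1\dots x_n$. Unless this rank is maximal, $T$ raises it by one and preserves $x_{n+1}x_{n+2}\dots$.

For almost every $x$, the time axis $\Z$ is thus divided into \emph{tiles of level $n$}, on each of which $r_n(T^sx)$ runs from $0$ to $b(v)-1$. A tile has a site $v$ and an \emph{address}, namely the common coordinates beyond the $n$-th. A tile with site $(i,j)$ splits into a left tile with site $(i,j-1)$ (digit $0$) and a right tile with site $(i-1,j)$ (digit $1$). All tiles we use are far from the axes, so consecutive tiles are numbered in binary by their addresses. In particular:
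\begin{equation}\label{nbr}
\parbox{0.85\textwidth}{if the address of a tile begins with $0^k1$, then that of its left neighbour begins with $1^k0$, and the neighbour's $u$ is smaller by $2(k-1)$.}
\end{equation}

For almost every $x$ we have $u(z_n(x))=0$ infinitely often. Also, for all large $n$, we have $|u(z_n(x))|\le2\sqrt{n\log n}$, and $x_1\dots x_{2n}$ has no run of length $3\log_2n$. The last fact implies, for any fixed $C$, that
\begin{equation}\label{near}
\parbox{0.85\textwidth}{the $C$ tiles of level $n$ nearest to $0$ have $u=u(z_n(x))+O(\log n)$,}
\end{equation}
since they lie in the tile of level $n+O(\log n)$ containing $0$.

Let $h$ be a real function of finitely many coordinates with $|h|\le1$. On a tile of large level, the values $h(T^sx)$ form a word $h_v$ that depends only on the site $v$. Put
\[F_v^h(\theta)=\sum_{0\le s<b(v)}h_v(s)e(s\theta),\qquad d\sigma_v^h=b(v)^{-1}|F_v^h(\theta)|^2\,d\theta .\]
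The measure $\sigma^h_v$ on $[0,1)$ has mass at most one.

\subsection{The backward walk}
Let $|z|=n$, and let $\PP_z$ be the uniform measure on words with site $z$. Under $\PP_z$, the sequence $Z_t=z_{n-2t}(x)$ is a Markov chain with steps $-(2,0)$, $-(1,1)$ and $-(0,2)$. We call $-(1,1)$ the \emph{diagonal} step, and we write $\mathcal F_t$ for the filtration of the chain.

Suppose $|u(z)|\le n/10$. Then each first step has probability at least $1/6$. Stirling's formula gives the following for large $t\le n/3$ and any site $v$ of level $n-2t$ within $C\sqrt t$ of the mean $(1-2t/n)z$:
\begin{equation}\label{llt}
\PP_z(Z_t=v\text{ and the last step is diagonal})\ge c(C)/\sqrt t .
\end{equation}

Given the chain, the pairs of digits at diagonal steps are independently $10$ or $01$ with equal probability. For a step into $Z_s$, exchanging the two changes $r_n$ by $b(Z_s)$. Hence $K_t(\theta)=\EE_z[e(\theta(r_n-r_{n-2t}))\mid\mathcal F_t]$ satisfies
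\[|K_t(\theta)|=\prod_{s\le t,\ \text{step $s$ diagonal}}|\cos\pi\theta b(Z_s)|.\]
An \emph{$\eta$-hit} is a diagonal step into a site with $\|\theta b\|\ge\eta$. Consider successive disjoint time intervals, called \emph{trials}, whose ends are stopping times. Suppose that each trial, given the past at its start, contains an $\eta$-hit with probability at least $c$. Repeated conditioning gives
\begin{equation}\label{trials}
\EE_z\big[|K_t|^2;\ k\text{ trials are completed by time }t\big]\le(1-c\sin^2\pi\eta)^k.
\end{equation}

\subsection{A counting lemma}
\begin{lem}\label{count}
Let $\Lambda\ge1$, and let $\Phi_1,\dots,\Phi_J$ be $\Lambda$-Lipschitz maps on subsets of $\mathbb R^k$, $k\le3$. Consider the sequences $a_s=\Phi_s(a_{s-1})$ such that $a_0$ lies in a given set of diameter $5$ and $\|a_s\|\le1/(5\Lambda)$ for all but at most $E$ indices. The number of resulting sequences $(\langle a_s\rangle)_{s\le J}$ is at most
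\[C(3\Lambda)^{6E}\sum_{l\le E}\binom{J+1}{l}.\]
\end{lem}
\begin{proof}
Fix the set of exceptional indices. Given $\langle a_{s-1}\rangle$, there are at most $(3\Lambda)^3$ values of $\langle a_s\rangle$. If neither $s-1$ nor $s$ is exceptional, two such values differ by at most $2/5+2/5$, so they are equal.
\end{proof}

For bounded $\Lambda$, $J=O(\log n)$ and $E=\ep\log n+O(1)$, the bound is $n^{H(\ep)+o(1)}$.

\section{Binomial coefficients modulo one}

In this section we show that small values of $\|\theta b\|$ on a box force a rational structure, and that the backward walk is likely to make a hit when it leaves that structure. A \emph{Pascal array} on a box is a function with $f(i,j)=f(i-1,j)+f(i,j-1)$ whenever all three sites lie in the box.

\begin{lem}\label{liouville}
Let $f$ be a Pascal array on $B(v,R)$ with $|f|\le1$. Every $s$-fold difference of $f$ at $v$, with steps $(6,0)$ or $(0,6)$, is $O_s(R^{1-s/2})$.
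\end{lem}
\begin{proof}
Let $U,V$ be the two backward shifts. Put $E=1-U-V$, $P=1-E^*E/9$ and $k=\lfloor R/2\rfloor$. For large $R$ we have $P^kf=f$ on $B(v,6s)$.

On the unit torus, the symbol of $E$ vanishes only at $(U,V)=(e^{\pm i\pi/3},e^{\mp i\pi/3})$, and both zeros are non-degenerate. Thus $|U^6-1|+|V^6-1|\le C|E|$. So if $\Delta$ is the given difference operator, the symbol of $\Delta P^k$ is at most $C|E|^s(1-|E|^2/9)^k\le Ck^{-s/2}$. Its kernel has $O(k^2)$ non-zero entries. By Parseval and Cauchy--Schwarz, the kernel has $\ell^1$ norm $O(k^{1-s/2})$.
\end{proof}

\begin{thm}\label{rigid}
For every $\alpha>0$ there is $\eta_1>0$ with the following property. Let $|v|=m$ be large, $|u(v)|\le m/10$ and $m^\alpha\le R\le m/100$. If $\|\theta b\|<\eta_1$ on $B(v,R)$, then there is a rational number $q$ such that
\[qb\in\Z\quad\text{and}\quad|\theta-q|\,b\le1/m\qquad\text{on }B(v,R/4).\]
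\end{thm}
\begin{proof}
Take $\eta_1<1/4$. Then $f=\theta b-\langle\theta b\rangle$ is a Pascal array on the box. Define
\[\cL f(i,j)=i\,f(i,j-1)-j\,f(i-1,j).\]
A direct calculation shows that $\cL$ maps Pascal arrays to Pascal arrays, and that $\cL b=0$. So $\phi=\cL f=-\cL\langle\theta b\rangle$ is an integer Pascal array. It is $O(m)$, and $\gcd(i,j)$ divides $\phi(i,j)$.

Fix $s$ with $\alpha(s/2-1)>1$. By Lemma \ref{liouville}, the $s$-fold differences of $\phi$ on $B(v,R/2)$ are integers of size $o(1)$, so they vanish. Let $\cP_s$ be the space of Pascal arrays on $\Z^2$ that are polynomials of degree less than $s$ on each coset of $6\Z^2$. On $B(v,R/2)$, the array $\phi$ agrees with an integer-valued element of $\cP_s$, whose coefficients are $O(m^C)$.

We describe $\cP_s$. It is spanned by arrays $\chi P$, with $\chi$ a character of $(\Z/6\Z)^2$ and $P$ a polynomial of some degree $d<s$. Put $\xi=\chi(-1,0)$ and $\xi'=\chi(0,-1)$. The terms of degree $d$ in Pascal's rule give $\xi+\xi'=1$, which leaves two characters. The terms of degree $d-1$ show that the leading part of $P$ is a multiple of $(\xi'i-\xi j)^d$. The operator $\cL$ multiplies the leading part by $\xi'i-\xi j$. Hence the arrays $\cL^d\chi$, $d<s$, form a basis, and
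\[\cP_1\oplus\cP_{s-1}\to\cP_s,\qquad(\phi_0,\psi)\mapsto\phi_0+\cL\psi,\]
is an isomorphism. It is defined over $\mathbb Q$. So $\phi=\phi_0+\cL\psi$, where $Q\phi_0$ and $Q\psi$ are integer-valued for an integer $Q=Q(s)$, and both are $O(m^C)$ on the box.

The array $Q\phi_0=Q\phi-\cL(Q\psi)$ has period $6$ and is divisible by $\gcd(i,j)$ on $B(v,R/2)$. For every prime $5\le p\le R/20$, this box contains a site with $p\mid i$ and $p\mid j$ in each coset of $6\Z^2$. The product of these primes is at least $e^{cR}$, which exceeds the bound $O(m^C)$. Thus $\phi_0=0$.

Now $f-\psi$ is a Pascal array annihilated by $\cL$. The relation $\cL(f-\psi)=0$ makes $(f-\psi)/b$ constant on each level, and Pascal's rule identifies the constants. So $f-\psi=\beta b$ on $B(v,R/3)$ for a real number $\beta$, and $|\beta|b=O(m^C)$ there. Since $b(i+1,j+1)\ge2b(i,j)$, we get $|\beta|b\le1/m$ on $B(v,R/4)$.

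If $\eta_1\le1/(2Q)$, it follows that $|\psi|<1/Q$, and hence $\psi=0$, on this box. Take $q=\theta-\beta$.
\end{proof}

Put $q_\theta(v)=\langle\theta b(v)\rangle/b(v)$. A time $t$ is a \emph{break} for $\theta$ if $q_\theta$ is not constant on the six sites $Z_t-(a,a')$ with $a,a'\ge0$ and $a+a'\le2$.

\begin{lem}\label{cycle}
For $0<\alpha<1/100$ there are $\eta_2,c_1>0$ with the following property. Fix $\theta_0>0$, let $N$ be large, and put $R=\lfloor N^\alpha\rfloor$. Let $\|\theta\|\ge\theta_0$, and let $z$ be central with $\sqrt N\le|z|\le2N$. Then the walk from $z$ has a stopping time $\xi\ge1$ such that:
\begin{enumerate}
\item $|Z_\xi|\ge|z|/3$;
\item with probability at least $c_1$, there is an $\eta_2$-hit by time $\xi$;
\item all breaks before $\xi$ lie in $[0,R^4]\cup[\xi-R,\xi]$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\eta_1$ from Theorem \ref{rigid} for the exponent $\alpha/2$. Call $v$ \emph{good} if $\|\theta b\|<\eta_1$ on $B(v,R)$. Run the walk until it reaches a good site, makes an $\eta_1/2$-hit, or has made $R^4$ steps.

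One of the first two events occurs with probability at least $1/2$. Indeed, from the current position, consider the site nearest to the mean position $R^2$ steps later. Either it is good, or by Pascal's rule some site within distance $R+1$ of it, at a level of the parity of $|z|$, has $\|\theta b\|\ge\eta_1/2$. By \eqref{llt}, each period of $2R^2$ steps therefore succeeds with conditional probability at least $c/R$.

If we have not stopped at a good site, let $\xi$ be the present time. Otherwise let $v=(i,j)$ be the good site, let $m=|v|$, and take $q$ from Theorem \ref{rigid}. Then $q\notin\Z$, because $\|\theta\|\ge\theta_0$. Throughout the cone $\{v-(a,a'):a,a'\ge0\}$ we have $|\theta-q|b\le1/m$.

Let $m_0$ be the highest level at which $qb\notin\Z$ somewhere in the cone. Then $m-m_0>R/4$. Also $m_0\ge m/2$, since $b(i,0)=b(0,j)=1$. Above level $m_0$ we have $q_\theta=q$ in the cone.

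By Pascal's rule, the values of $qb$ modulo one along level $m_0$ of the cone are alternately $\beta$ and $-\beta$, with $\beta\notin\Z$. The identity $(i'+1)b(i'+1,j')=(i'+j'+1)b(i',j')$ gives $(m_0+1)\beta\in\Z$. So we may assume $1/m\le\beta\le1/2$.

Choose $d\in\{\lceil4/\alpha\rceil,\lceil4/\alpha\rceil+1\}$ so that the walk visits level $m_0-d$, and let $\xi$ be the time of that visit. Then (1) and (3) hold. Let $t$ be the number of steps from $v$ to that level, and let $I$ consist of the $\lfloor\sqrt t\rfloor$ sites of that level nearest to the mean. On $I$, the sequence $g(i')=(-1)^{i'}qb(i',m_0-d-i')$ has constant $d$-th difference $\pm\beta$ modulo one.

Put $h=\lfloor\#I/2d\rfloor$, so that $h^d\ge m$. There are integers $1\le h_1,\dots,h_d\le h$ with $1/4\le h_1\cdots h_d\beta\le1/2$. To find them, multiply $\beta$ by $h$ as long as the result stays below $1/4$, and then by the least integer that reaches $1/4$. The difference of $g$ with steps $h_1,\dots,h_d$ is $\pm h_1\cdots h_d\beta$ modulo one. So one of its $2^d$ terms has $\|g\|\ge2^{-d-2}$.

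This holds for at least $\#I/2$ base points. Hence a proportion at least $2^{-d-1}$ of the sites of $I$ have $\|\theta b\|\ge2^{-d-3}$. Now (2) follows from \eqref{llt}.
\end{proof}

The last lemma of this section says that long stretches without breaks require unusually small denominators.

\begin{lem}\label{gcd}
Let $q\ne0$ and $k\ge1$. Suppose $qb\in\Z$ along a path that descends by unit steps from level $m+k+1$ to level $m$, and whose top site has both coordinates larger than $k$. Then $1/|q|\le2^{m+k}(k/m)^{k/2}$.
\end{lem}
\begin{proof}
By Pascal's rule and induction up the path, $qb\in\Z$ on the whole cone below the top site, down to level $m$. This includes $k+2$ consecutive sites of level $m$. So $qc_l$ and $qc_{l+1}$ are integers for some $l<m$, where $\sum c_lx^l=(1+x)^m(1-x)^k$.

The recurrence $(l+1)c_{l+1}=(m-k)c_l-(m+k-l+1)c_{l-1}$ and the value $c_0=1$ show that $c_l$ and $c_{l+1}$ are not both zero. Finally, every coefficient is at most $\max_{|x|=1}|1+x|^m|1-x|^k\le2^{m+k}(k/m)^{k/2}$.
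\end{proof}

\section{Spectral measures of thin sets}

In this section we show that the measures $\sigma_z^h$ are spread out at their finest scales.

\begin{defn}
A measurable set $G\subset[0,1)$ is \emph{$\delta$-thin at the site $z$} if every interval of length $1/(\gamma(z)b(z))$ meets $G$ in measure at most $|z|^\delta/b(z)$.
\end{defn}

A few exceptional routes must be discarded first. Let $N$ be a power of two. Put $w=\lfloor\frac1{10}\log_2N\rfloor$, $W=20w$, and
\[\bb(v)=\big(b(v-(3,1)),\,b(v-(2,2)),\,b(v-(1,3))\big).\]
A \emph{segment} is a sequence $v_0,\dots,v_W$ of central sites with levels in $[N/2,2N]$ and increments in $\{(2,0),(1,1),(0,2)\}$. Given $\eta,\ep>0$, the segment is \emph{resonant} if there is a real number $\beta$ such that $1\le\beta b(v_0)\le5$ and $\|\beta\bb(v_s)\|\le2\eta$ for all but at most $2\ep\log N+1$ indices $s$.

\begin{lem}\label{resonant}
There are absolute constants $0<\eta<1/100$ and $\ep>0$ such that, for each sequence of increments, at most $N^{1/10}$ segments are resonant.
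\end{lem}
\begin{proof}
If $a_l=\beta\binom m{i+l}$, then
\begin{equation}\label{affine}
\frac{a_l}{a_l+a_{l+1}}=\frac{i+l+1}{m+1}
\end{equation}
is affine in $l$. So $a_{-1},a_0,a_1$ determine $a_{-3},\dots,a_3$ by fixed rational functions that are homogeneous of degree one. These functions are Lipschitz on the convex cone of positive vectors whose coordinate ratios lie in $[0.99,1.01]$. By Pascal's rule, $\beta\bb(v_s)$ is therefore a Lipschitz function of $\beta\bb(v_{s-1})$, and this function depends only on the increment.

For small $\eta$ and $\ep$, Lemma \ref{count} leaves at most $N^{1/10}$ values of $\langle\beta\bb(v_W)\rangle$. The entries of this vector exceed $N^{3.5}$. So it determines two consecutive quotients \eqref{affine} to within $O(N^{-3.5})$. Their difference determines $m$, and then either quotient determines $i$. Thus the vector determines the segment.
\end{proof}

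\begin{thm}\label{thin}
There are $\delta\in(0,1)$ and a function $\rho\ge0$ on sites, with $\rho(z_n(x))\to0$ for $\mu$-almost every $x$, such that the following holds. For fixed $h$ and $\theta_0>0$,
\[\sigma_z^h(G)\le2\rho(z)+o(1)\qquad\text{as }|z|\to\infty,\]
uniformly over sets $G\subset\{\|\theta\|\ge\theta_0\}$ that are $\delta$-thin at $z$.
\end{thm}
\begin{proof}
Let $n=|z|\in[N,2N)$, and take $\eta,\ep$ from Lemma \ref{resonant}. Call $t$ a \emph{defect} for $\theta$ if $\|\theta\bb(Z_t)\|\ge\eta$. After a defect at a central site, the next two steps contain an $\eta$-hit with probability at least $1/36$. By \eqref{trials}, there is an absolute $c_0>0$ such that
\begin{equation}\label{defects}
\EE_z\big[|K_t|^2;\ Z_0,\dots,Z_t\text{ are central, more than $E$ defects in }[0,t]\big]\le Ce^{-c_0E}.
\end{equation}
Put $\alpha=\min(1/200,\,c_0\ep/40)$, $R=\lfloor N^\alpha\rfloor$ and $t_*=\lfloor(n-\sqrt n)/2\rfloor$.

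\medskip
\emph{Step 1: the function $\rho$.}
Let $\cR_t$ be the event that $Z_0,\dots,Z_t$ are central and that no resonant segment occurs, read upwards, among the $Z_s$ with $s\le\min(t,R^{10})$. Put $\cR=\cR_{t_*}$ and $\rho(z)=\PP_z(\cR^c)$.

Under $\mu$, the path $z_m(x)$ passes through a given site of level at least $N/2$ with probability $O(N^{-1/2})$, and its later increments are independent of this. By Lemma \ref{resonant}, the expected number of resonant segments on the path is $O(N^{-2/5})$. Each of them matters for $O(R^{10})=O(N^{1/20})$ values of $n$. Non-central sites have superpolynomially small probability. Hence $\sum_n\int\rho(z_n)\,d\mu<\infty$, and $\rho(z_n)\to0$ almost surely.

\medskip
\emph{Step 2: a stopping time.}
We will choose a large constant $A$ and constants $0=\ep_0<\ep_1<\dots<\ep_{20}=\ep$. Put $j(t)=\min(20,\max(1,\lceil t/w\rceil))$, and divide time into consecutive \emph{blocks} of length $R^4$. Let $\tau(\theta)$ be the first time $t$ at which one of the following holds:
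\begin{itemize}
\item[(a)] $t\le R^{10}$, and there are more than $\ep_{j(t)}\log N$ defects in $[0,t]$;
\item[(b)] the breaks in $[t-R^{10},t]$ meet more than $A\log N$ blocks;
\item[(c)] $t=t_*$.
\end{itemize}
Put $S_t(\theta)=\EE_z[1_\cR\,h\,e(\theta r_{n-2t})\mid\mathcal F_t]$. Then
\[\frac{F_z^h(\theta)}{b(z)}=\EE_z[1_{\cR^c}h\,e(\theta r_n)]+\sum_t\EE_z[1_{\{\tau=t\}}K_tS_t].\]
By Parseval, the first term has squared $L^2$ norm at most $\rho(z)/b(z)$.

The polynomial $S_t$ vanishes outside $\cR_t$. Its frequencies lie in $[0,b(Z_t))$, and its coefficients are at most $1/b(Z_t)$. Divide $[0,1)$ into intervals $I$ of length $1/b(Z_t)$. The inequality $\sup_I|S_t|^2\le b(Z_t)\int_I|S_t|^2+2\int_I|S_tS_t'|$ and Parseval give $\sum_I\sup_I|S_t|^2\le C$.

Define
\[\kappa_t=\sup_{\theta\in G}\EE_z[|K_t|^2;\ \tau=t,\ \cR_t],\qquad
\cM_t=\sup b(z)\,\mathrm{Leb}\{\theta\in G\cap I:\tau(\theta)\ge t\},\]
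where the second supremum is over routes in $\cR_t$ and over the intervals $I$. By Cauchy--Schwarz, for $\theta\in G$,
\[|\EE_z[1_{\{\tau=t\}}K_tS_t]|^2\le\kappa_t\,\EE_z[1_{\{\tau=t\}}|S_t|^2].\]
Integrating over $G$, we obtain
\begin{equation}\label{sieve}
\sigma^h_z(G)^{1/2}\le\rho(z)^{1/2}+C\sum_t(\kappa_t\cM_t)^{1/2}.
\end{equation}

\medskip
\emph{Step 3: the bound on $\kappa_t$.}
Rule (a) is covered by \eqref{defects}. For the other two rules we repeat the stopping time of Lemma \ref{cycle} and use the resulting intervals as trials.

The breaks in one trial meet at most four blocks. Start the trials at time $\max(0,t-R^{10})$. If (b) holds, at least $\frac A4\log N-2$ trials are completed by time $t$. We fix $A$ so large that \eqref{trials} then gives the bound $N^{-4}$.

For (c), start the trials at time $0$. Each trial divides the level by at most $3$, so at least $c\log N$ are completed by time $t_*$. Altogether, for some $c_2>0$ depending only on $\alpha$,
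\begin{equation}\label{kappa}
\kappa_t\le CN^{-c_0\ep_{j(t)}}1_{\{t\le R^{10}\}}+N^{-4}+CN^{-c_2}1_{\{t=t_*\}}.
\end{equation}

\medskip
\emph{Step 4: the bound on $\cM_t$.}
We claim that
\begin{equation}\label{mult}
\cM_t\le N^{H(\ep_{j(t)-1})+\delta+o(1)},\qquad\text{where }H(0)=0.
\end{equation}
Fix a route in $\cR_t$. Along it, $3\le b(Z_s)/b(Z_{s+1})\le5$.

First let $t\le W$, and write $j=j(t)$. If $j=1$, the claim follows from thinness, because $5^w\le1/\gamma(z)$.

Let $j>1$. Define $a_s$ to be the difference of the outer entries of $\bb(Z_s)$ if $|u(z)|\ge\log^2n$, and the second difference of its entries otherwise. Let $m,u,b$ refer to the middle site of $\bb(Z_s)$. Up to sign, these two quantities are
\[\frac{4u(m+1)}{(m+2)^2-u^2}\,b\qquad\text{and}\qquad\frac{4(u^2-m-2)}{(m+2)^2-u^2}\,b.\]
In both cases, for $s\le t$, we have $|a_s|=\gamma(z)b(Z_s)N^{o(1)}$ and $|a_{s-1}/a_s|\le5$. In particular $|a_{(j-1)w}|\le b(Z_t)$.

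If $\tau(\theta)\ge t$, then $\|\theta a_s\|\le4\eta$ for all but at most $\ep_{j-1}\log N$ indices $s\le(j-1)w$. Apply Lemma \ref{count} to $\theta a_{(j-1)w},\dots,\theta a_0$. Within any interval of length $1/b(Z_t)$, these $\theta$ are covered by $N^{H(\ep_{j-1})+o(1)}$ intervals of length $1/|a_0|$. Thinness now gives \eqref{mult}.

Next let $t>W$. By the case $t=W$, it is enough to show that any $\theta,\theta'\in I$ with $\tau(\theta),\tau(\theta')\ge t$ satisfy $\beta:=|\theta-\theta'|\le1/b(Z_W)$. Suppose not. Then there is $s\in[W,t]$ with $1\le\beta b(Z_s)\le5$.

If $s\le R^{10}$, each of $\theta,\theta'$ has at most $\ep\log N$ defects before time $s$. So the segment $Z_s,\dots,Z_{s-W}$ is resonant, contrary to $\cR_t$.

If $s>R^{10}$, the breaks of $\theta$ and $\theta'$ in $[s-R^{10},s)$ meet at most $2A\log N$ blocks. For a constant $\zeta\in(0,1)$, consider the disjoint time intervals $(s-(1+\zeta)\ell,\,s-\ell]$, where $\ell=R^7(1+\zeta)^i$, $i\ge0$ and $\ell\le R^9$. Each block meets at most two of them. If $\zeta$ is small in terms of $A$ and $\alpha$, there are more than $4A\log N$ of these intervals. So one of them contains no break for either $\theta$ or $\theta'$.

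On this interval, $q=q_\theta-q_{\theta'}$ is constant along a path of unit steps through the sites of the walk, and $qb\in\Z$ along that path. At its sites,
\[|\theta-\theta'-q|\le1/b<\beta.\]
Hence $0<|q|\le2\beta\le10/b(Z_s)$. Apply Lemma \ref{gcd} to the lowest part of the path, with $k=\lfloor\zeta\ell\rfloor$. The bottom level $m$ satisfies $m\le|Z_s|+2\ell+2$ and $k/m\le n^{-2/5}$. Therefore
\[2^{|Z_s|}e^{-C\log^2n}\le b(Z_s)\le C\,2^{|Z_s|+3\ell}\,n^{-k/5}.\]
This is impossible for large $n$, since $\ell\ge R^7$. So \eqref{mult} is proved.

\medskip
\emph{Step 5: the choice of constants.}
By \eqref{kappa} and \eqref{mult}, the sum in \eqref{sieve} is at most
\[\sum_{j=1}^{19}N^{\frac12(H(\ep_{j-1})+\delta-c_0\ep_j)+o(1)}
+N^{\frac12(H(\ep_{19})+\delta)+o(1)}\big(R^{10}N^{-c_0\ep/2}+N^{-1}+N^{-c_2/2}\big).\]
Here $R^{10}\le N^{c_0\ep/4}$, and $c_2$ does not depend on $\ep_1,\dots,\ep_{19}$. Choose $\ep_{19},\ep_{18},\dots,\ep_1,\delta$ in this order, each small enough in terms of the preceding ones. The sum then tends to zero.
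\end{proof}

\section{Shearing of two orbits}

In this section we compare the tiles of two points $x$ and $y$. A \emph{pair} consists of an $x$-tile and a $y$-tile of the same level $n$. We write $v,v'$ for their sites and $u,u'$ for the $u$-coordinates of these, and we put $b=b(v)$ and $\gamma=\gamma(v)$. The \emph{offset} $D$ is the left endpoint of the $y$-tile minus that of the $x$-tile. The \emph{overlap} is the intersection of the two tiles.

\begin{defn}
Suppose that $v$ is central and $\big||u|-|u'|\big|\le\log^2n$. The pair has \emph{type $A_K$} if its overlap has length at least $b/6$ and $|u-u'|\ge K$. It has \emph{type $B$} if $u\ne u'$ and $|D|\le b\gamma\log^8n$.
\end{defn}

\begin{lem}\label{pairs}
For every $K\in\N$ there is $C_K$ with the following property. Let $x,y$ satisfy the almost sure properties of Section 2.2 and lie on different orbits. Then at infinitely many levels there is a pair of type $A_K$ or $B$ contained in $[-C_Kb,C_Kb]$.
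\end{lem}
\begin{proof}
The quantity $|u(z_n(x))|-|u(z_n(y))|$ is even and changes by at most two at each step. It is non-positive infinitely often and non-negative infinitely often. So it vanishes for infinitely many $n$. Fix such a large $n$. By \eqref{near}, the conditions on $u,u'$ common to both types will hold for all tiles used below.

Pair the $x$-tile containing $0$ with the $y$-tile whose left endpoint is nearest to its own. By \eqref{model}, $|D|\le(\frac12+o(1))b$.

\emph{Case 1: $|D|>b\gamma\log^5n$.} Let $t\ge0$ be least with $2^t|D|\ge b/4$. Consider the tiles of level $n-t$ within $2^{K+2}$ tiles of $0$. By \eqref{model}, up to errors $o(2^{-t}b)$, the endpoints of the $x$-tiles and of the $y$-tiles form two progressions with difference $2^{-t}b$, displaced by $D$.

One of these $x$-tiles has an address beginning with $0^{K+1}$. By \eqref{nbr}, its $u$ differs from that of its left neighbour by at least $2K$. A single $y$-tile overlaps each of the two in length at least $2^{-t}b/5$. So one of the two resulting pairs has type $A_K$.

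\emph{Case 2: $|D|\le b\gamma\log^5n$.} If the sites differ, the pair has type $B$. Suppose they are equal. Since the orbits are different, the addresses differ. Pass to the ancestors of the two tiles at the last level $m\ge n$ before the first differing digit. These still have equal sites and offset $D$.

Let $b_m,\gamma_m$ refer to this common site. Then $b_m\ge(3/2)^{m-n}b$ and $\gamma_m\ge\gamma/(1+m-n)^2$, so $|D|\le Cb_m\gamma_m\log^5m$. One address now begins with $1$ and the other with $0$. By \eqref{nbr}, the two left neighbours have different sites. By \eqref{near} and \eqref{model}, they form a pair of type $B$.
\end{proof}

We need a fact about binary subtraction.

\begin{lem}\label{digits}
Let $a$ be uniform on the integers in $[0,2^L)$. Let $P\in\Z$ and $a'=a-P\bmod2^L$. For $1\le t\le L$, let $s_t,s_t'$ be the sums of the $t$ leading binary digits of $a,a'$. Then for every integer $k$,
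\[\PP(s_t+s_t'=k)\le Ct^{-1/2},\qquad\PP(s_t-s_t'=k)\le C(1+|k|)^{-1/3}.\]
\end{lem}
\begin{proof}
Let $a_l,a_l',P_l$ be the digits of weight $2^l$, with $P$ taken modulo $2^L$. Let $c_l$ be the borrow into position $l$, so that $a_l'=a_l-P_l-c_l+2c_{l+1}$. Call $l$ a \emph{reset} if $a_l\ne P_l$. Resets occur independently with probability $1/2$. At a reset $c_{l+1}=P_l$, and otherwise $c_{l+1}=c_l$.

Suppose that $l-1,l,l+1$ are among the $t$ leading positions and that $l\pm1$ are resets. Changing $a_l$ affects no borrow except $c_{l+1}$, and it affects $c_{l+1}$ exactly when $P_l\ne P_{l-1}$. So it always changes $s_t+s_t'$, and it changes $s_t-s_t'$ when $P_l\ne P_{l-1}$. These changes do not depend on the remaining digits.

Among $J'$ such positions $l$ spaced at least three apart, the number flanked by resets is binomial with parameters $J'$ and $1/4$. Condition on all digits other than the flanked ones. The Littlewood--Offord--Erd\H{o}s inequality \cite{E45} says that a sum of $r$ independent fair two-valued variables takes any value with probability $O(r^{-1/2})$. This gives the first bound. It also gives $\PP(s_t-s_t'=k)\le CJ^{-1/2}$, where $J$ is the number of runs in the $t$ leading digits of $P$.

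On the other hand, $a_l'\ne a_l$ only if $c_l\ne P_l$. Within a run of $P$, this stops at the first reset. So $\EE|s_t-s_t'|\le2J$, and $\PP(s_t-s'_t=k)\le2J/|k|$ for $k\neq0$. The smaller of the two estimates gives the second bound.
\end{proof}

Now we can show that the offsets inside a pair of either type are spread over many scales.

\begin{lem}\label{shear}
For every $\delta\in(0,1)$ there is $K$ with the following property. Fix $\ep>0$, and take a pair of type $A_K$ or $B$ of large level $n$. Then for some $L\le\log_2n$ it contains at least $2^L/8$ pairs of level $n-L$ with disjoint overlaps. These can be divided into families such that, in each family:
\begin{enumerate}
\item all members have the same sites $(z,z')$, with $b(z)\sim b(z')\sim2^{-L}b$, and overlaps of length at least $b(z)/3$;
\item if $\widehat\nu(\theta)$ is the average of $e(\theta D)$ over the offsets $D$ of the members, then $\{\theta:|\widehat\nu(\theta)|\ge\ep\}$ is $\delta$-thin at $z$.
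\end{enumerate}
\end{lem}
\begin{proof}
We will choose a small $\zeta$, then a large integer $M$, and then $K$. Let $L=JM$ be the largest multiple of $M$ with $2^L\le\gamma^{\delta/4-1}$. Then $L\asymp\log n$ and $\gamma\log^8n=o(2^{-L})$.

Number the subtiles of level $n-L$ of each tile by $0,\dots,2^L-1$ from the left. Put $P=\langle2^LD/b\rangle$, so that $P=0$ for type $B$. Pair the $x$-subtile $a$ with the $y$-subtile $a'=a-P$. Both numbers are in range for at least $2^L/7$ values of $a$. By \eqref{model}, each such overlap has length at least $(\frac12-o(1))2^{-L}b$.

Cut the $L$ digits into $J$ groups of length $M$, numbered $s=0,\dots,J-1$ from the leading end. Put two values of $a$ in the same family if, in the subtraction modulo $2^L$, they have the same borrow out of every group, and the same digit sums of $a$ and of $a'$ in every group. The last borrow decides whether $a-P$ is in range.

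A family fixes the sites of both subtiles at all levels $n-sM$. Call their $u$-coordinates $u_s,u_s'$. This gives (1). A family is also a product $\prod_s\Omega_s$ of sets of $M$-digit numbers, and on it the offset has the form $D+\sum_s\psi_s(\alpha_s)$ with $\alpha_s\in\Omega_s$. Thus $|\widehat\nu|=\prod_s|\widehat\nu_s|$, where $\nu_s$ is the law of $\psi_s$.

Call the group $s$ \emph{active} if $\#\Omega_s\ge2$, $|u_s+u_s'|>2M$, and, in the case of type $A_K$, also $|u_s-u_s'|>2M$. For uniform $a$, the first condition fails with probability at most $2(M+1)^22^{-M}$. By Lemma \ref{digits}, the other two fail with probabilities at most $CM(1+sM)^{-1/2}$ and $CMK^{-1/3}$, provided $K\ge4M$. Choose $M$ and then $K$ so that the expected number of inactive groups is at most $\zeta J/100$. Keep the families that are in range and have at most $\zeta J$ inactive groups. By Markov's inequality, they contain at least $2^L/8$ pairs.

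Fix such a family. For active $s$, take $\alpha<\tilde\alpha$ in $\Omega_s$ and put $\omega_s=\psi_s(\tilde\alpha)-\psi_s(\alpha)$. The borrows are fixed, so the corresponding $M$-digit groups of $a'$ also differ by $\tilde\alpha-\alpha$. Hence $\omega_s$ is a sum of $\tilde\alpha-\alpha$ terms $b(v_*')-b(v_*)$, where $v_*,v_*'$ are sites of level $n-(s+1)M$ with $|u_*-u_s|\le M$ and $|u_*'-u_s'|\le M$.

In every term, $u_*+u_*'$ has the sign of $u_s+u_s'$, and $u_*-u_*'$ has the sign of $u_s-u_s'$. For type $B$ the second statement holds because $a'=a$, so that $u_*-u_*'=u-u'\ne0$. By \eqref{mono}, all terms have the same sign. So $|\omega_s|$ is within a factor $2^{CM}$ of
\[\bar\omega_s=2^{-sM}\,\frac bn\,\big(1+\big||u_s|-|u_s'|\big|\big)\big(1+|u_s|+|u_s'|\big)=2^{-sM}b\gamma\,n^{o(1)}.\]
For inactive $s$, put $\omega_s=\bar\omega_s$. Then $|\omega_{s-1}/\omega_s|\le\Lambda:=2^{CM}$ for all $s$, with $C$ absolute.

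For active $s$ we have $|\widehat\nu_s(\theta)|\le1-c(M)\|\theta\omega_s\|^2$. If $|\widehat\nu(\theta)|\ge\ep$, it follows that $\|\theta\omega_s\|\le1/(5\Lambda)$ for all but $\zeta J+O_{M,\ep}(1)$ indices. Apply Lemma \ref{count} to $\theta\omega_{J-1},\dots,\theta\omega_0$. Within an interval of length $1/|\omega_{J-1}|$, these $\theta$ are covered by $n^{H(\zeta)+o(1)}$ intervals of length $1/|\omega_0|$. The function $H$ does not depend on $M$, because $\Lambda^J=2^{CL}\le n^C$.

Finally, $|\omega_{J-1}|=\gamma(z)b(z)n^{o(1)}$ and $|\omega_0|\ge b(z)n^{-\delta/4-o(1)}$. So (2) holds once $H(\zeta)\le\delta/2$.
\end{proof}

\section{Self-joinings and the relation of sensitivity in the mean}

We are ready to prove the main result.

\begin{thm}\label{main}
The Pascal automorphism $(X,\mu,T)$ has minimal self-joinings.
\end{thm}
\begin{proof}
Let $\lambda$ be an ergodic self-joining that is none of the $\Delta_k$. Each graph $\{y=T^kx\}$ is invariant, so it is $\lambda$-null. Thus $x$ and $y$ lie on different orbits almost surely.

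Let $h,g$ be real functions of finitely many coordinates, bounded by one. Put
\[\Phi(x,y)=(h(Tx)-h(x))\,g(y),\qquad Q=\int\Phi\,d\lambda .\]
We will show that $Q=0$. Take $\delta$ and $\rho$ from Theorem \ref{thin}, $K$ from Lemma \ref{shear}, and $C_K$ from Lemma \ref{pairs}. Fix $0<\ep<1/2$.

Let $\Omega$ be the set of $(x,y)$ with the following two properties. First, the average of $\Phi(T^sx,T^sy)$ over every interval that contains $0$ and has length at least $m_0$ is within $\ep$ of $Q$. Second, $\rho(z_m(x))\le\ep^2$ for all $m\ge m_0$. By Birkhoff's theorem and Theorem \ref{thin}, we can choose $m_0$ so that $\lambda(\Omega^c)<\ep/(100C_K)$.

Choose $(x,y)$ to which Lemma \ref{pairs} applies and whose orbit visits $\Omega$ with the right frequency in both time directions. Take a pair of very large level from that lemma. At most $3C_Kb\,\ep/(100C_K)$ times $s\in[-C_Kb,C_Kb]$ have $(T^sx,T^sy)\notin\Omega$.

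Lemma \ref{shear} gives at least $2^L/8$ disjoint overlaps in this interval, each of length at least $2^{-L}b/4$. So in some family, all but a proportion $\ep$ of the overlaps contain a visit to $\Omega$. Let $(z,z')$ be the sites of this family. Let $\Sigma$ be the average, over its members, of the sum of $\Phi(T^sx,T^sy)$ over the overlap. The definition of $\Omega$ gives
\begin{equation}\label{lower}
\rho(z)\le\ep^2\qquad\text{and}\qquad|\Sigma|\ge(|Q|/3-C\ep)\,b(z).
\end{equation}

For a member with offset $D$, the sum over the overlap equals
\[\int_0^1(e(-\theta)-1)\,F_z^h(\theta)\,\overline{F^g_{z'}(\theta)}\,e(-D\theta)\,d\theta+O(1).\]
Average over the family and apply Cauchy--Schwarz. This gives
\[|\Sigma|\le\sqrt{b(z)b(z')}\,\Big(\int|1-e(\theta)|^2\,|\widehat\nu(\theta)|^2\,d\sigma_z^h\Big)^{1/2}+O(1).\]
Outside $G=\{\theta:\|\theta\|\ge\ep,\ |\widehat\nu(\theta)|\ge\ep\}$, the integrand is at most $C\ep^2$. The set $G$ is $\delta$-thin at $z$, so Theorem \ref{thin} gives $\sigma_z^h(G)\le2\ep^2+o(1)$. Therefore $|\Sigma|\le C\ep\,b(z)$. Comparing with \eqref{lower}, we get $|Q|\le C\ep$, and so $Q=0$.

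Functions of finitely many coordinates are dense in $L^2(\mu)$. Hence $\EE_\lambda[g(y)\mid x]$ is $T$-invariant, and by ergodicity it equals $\int g\,d\mu$. Thus $\lambda=\mu\times\mu$.
\end{proof}

The next consequences are standard \cite{Ru}. We include the short argument.

\begin{cor}\label{cor}
The Pascal automorphism is weakly mixing. Every measure-preserving map commuting with it is a power of $T$, and every factor of it is either trivial or the whole system.
\end{cor}
\begin{proof}
The ergodic components of $\mu\times\mu$ are self-joinings, and $\mu\times\mu$ gives no mass to the graphs of the powers of $T$. So $\mu\times\mu$ is ergodic. The graph of a commuting map carries an ergodic self-joining other than $\mu\times\mu$, which must be some $\Delta_k$.

The relatively independent joining over a factor has the form $a\,\mu\times\mu+\sum_ka_k\Delta_k$. For a set $E$ of the factor with $0<\mu(E)<1$,
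\[\mu(E)=a\mu(E)^2+\sum_ka_k\,\mu(E\cap T^{-k}E).\]
All non-zero powers of $T$ are ergodic, so this forces $a_0=1$. Then the factor is the whole system.
\end{proof}

We end by returning to the relations of \cite{QZ}. A pair $(y,y')$ lies in $Q_{me}(Y,S)$ if $y=y'$ or if, for all neighbourhoods $V$ of $y$ and $V'$ of $y'$, there is $c>0$ with the following property. There are pairs arbitrarily close to the diagonal that spend a proportion more than $c$ of some initial time interval in $V\times V'$.

A factor map is \emph{Banach proximal} if any two points with the same image stay within any given distance of each other outside a set of times of Banach density zero. Strictly ergodic models of $(X,\mu,T)$ exist by the Jewett--Krieger theorem.

\begin{thm}\label{models}
Let $(Y,S)$ be a strictly ergodic model of the Pascal automorphism. Then:
\begin{enumerate}
\item $Q_{me}(Y,S)=Y\times Y$, so the maximal mean equicontinuous factor is trivial;
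\item every factor map from $(Y,S)$ onto a system with more than one point is Banach proximal.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\nu$ be the invariant measure. It has full support.

(1) The measure $\nu\times\nu$ is ergodic, so its generic points are dense in $Y\times Y$. Some of them are arbitrarily close to the diagonal, and all of them visit $V\times V'$ with lower frequency at least $\nu(V)\nu(V')$. The last assertion follows because $Q_{me}$ passes to factors and equals the diagonal in a mean equicontinuous system \cite{QZ}.

(2) Let $\pi$ be the factor map. The measure $\pi_*\nu$ has full support, so it is not a point mass. By Corollary \ref{cor}, $\pi$ is injective on a set of full $\nu$-measure.

Every invariant measure on the closed set $\{\pi(y)=\pi(y')\}$ has both marginals equal to $\nu$. It is therefore carried by the diagonal. Suppose some pair in this set stayed a definite distance apart on a set of times of positive upper Banach density. Then a limit of its empirical measures would be an invariant measure on this set giving mass to the complement of the diagonal, which is a contradiction.
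\end{proof}

\end{document}
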